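\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\newcommand{\Prob}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\bft}{\mathbf t}\newcommand{\eps}{\varepsilon}
\newcommand{\Gbar}{\overline{\Gamma}}\newcommand{\grS}{\mathfrak S}
\newcommand{\grT}{\mathfrak T}
\newcommand{\calB}{\mathcal B}\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}\newcommand{\calP}{\mathcal P}

\begin{document}
\title[Conic bundles over abelian varieties]{On the Hasse principle:\\
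conic bundles over abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that when $A$ is an abelian variety over $\Q$ of rank at least $2$, almost every conic bundle over $A$ that survives the Mordell--Weil sieve has a rational point. Hence the Brauer--Manin obstruction is the only obstruction to the Hasse principle for almost all conic bundles over an elliptic curve of rank at least $2$ with finite Tate--Shafarevich group. The same holds unconditionally over a product of two or more elliptic curves of analytic rank $1$.
\end{abstract}
\maketitle

\section{Introduction}
By a classical theorem of Legendre, a conic over $\Q$ has a rational point as soon as it has points over every completion. For families of conics parametrised by the projective line, Colliot-Th\'el\`ene and Sansuc conjectured that the Brauer--Manin obstruction accounts for every failure of the Hasse principle. This is known for Ch\^atelet surfaces \cite{CSS}, and when the degenerate fibres are all defined over $\Q$ (see \cite{BMS}, and \cite{AW} for a recent extension). Following work of Skorobogatov and Sofos \cite{SS} and of Browning, Sofos and Ter\"av\"ainen \cite{BST}, it has been confirmed for almost all such surfaces by Frei and Sofos \cite{FS}.

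A curve of genus at least $2$ has finitely many rational points, so among curves the remaining base of interest is an elliptic curve. Here the known conclusions are largely negative. Over real quadratic fields there are conic bundles with neither a rational point nor a Brauer--Manin obstruction. These are due to Colliot-Th\'el\`ene, P\'al and Skorobogatov \cite{CPS} for a base of rank $0$, and to Berg and Nakahara \cite{BN} for a base of rank $1$. Bhakta, Loughran, Rydin Myerson and Nakahara \cite{BLMN} bound the number of soluble fibres from above, and in \cite[\S1.4]{BLMN} they stress the difficulty of obtaining any lower bound. These works leave the following question unanswered.

\begin{question}\label{q1.1}
Let $E$ be an elliptic curve over $\Q$ of positive rank. For a typical conic bundle over $E$, is the Brauer--Manin obstruction the only obstruction to the Hasse principle?
\end{question}

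\noindent Our purpose here is to establish a local-global principle for almost all conic bundles over any abelian variety of rank at least $2$. Granted the finiteness of the Tate--Shafarevich group, it answers Question \ref{q1.1} affirmatively in every rank other than $1$.

Fix an abelian variety $A\subset \mathbf P^n$ over $\Q$, and let $r$ be the rank of $\Gamma=A(\Q)$. Write $h(P)$ for the logarithmic height of $P\in\Gamma$. Fix also positive integers $d_1,d_2,d_3$ of the same parity. When $F=(f_{ij})$ is a family of forms $f_{ij}\in\Z[t_0,\ldots,t_n]$ of respective degrees $(d_i+d_j)/2$, put
\[
Q_F(\bft)=\sum_{1\le i\le j\le 3}f_{ij}(\bft)x_ix_j .
\]
The vanishing of this quadratic form defines a conic bundle $X_F\to A$ inside a $\mathbf P^2$-bundle over $A$. We identify $F$ with its vector of coefficients in $\Z^m$, and write $|F|$ for the maximum norm. Densities, and the phrase \emph{almost all}, refer to the boxes $|F|\le H$ as $H\to\infty$. By Bertini's theorem, almost all $X_F$ are smooth.

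Let $\Gbar$ be the closure of $\Gamma$ in $A(\R)\times\prod_pA(\Q_p)$. We call $F$ \emph{eligible} when some adelic point of $X_F$ lies above a point of $\Gbar$. This says that $X_F$ survives the Mordell--Weil sieve, and it is plainly necessary for the existence of a rational point.

\begin{theorem}\label{t1.2}
Suppose that $r\ge2$, and let $\Theta(H)\to\infty$. Then the eligible $F$ possess a positive density. For all but $o(H^m)$ of the eligible $F$ with $|F|\le H$, the variety $X_F$ has a rational point, lying above a point $P$ with $h(P)\le\Theta(H)(\log H)^{1/r}$.
\end{theorem}

\begin{corollary}\label{c1.3}
Suppose that $r\ge2$, that $A$ is isogenous to a product of one or more elliptic curves of positive rank, and that the Tate--Shafarevich group of $A$ is finite. Then for almost all $F$, the Brauer--Manin obstruction is the only obstruction to the Hasse principle on $X_F$.
\end{corollary}

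By modularity and the theorems of Gross--Zagier and Kolyvagin \cite{GZ,Kol}, these hypotheses hold for every product of two or more elliptic curves of analytic rank $1$. An example is the square of the curve $y^2+y=x^3-x$.

The height bound in Theorem \ref{t1.2} is best possible. Denote by $\calN(H;B)$ the number of $F$ with $|F|\le H$ for which $X_F$ has a rational point above some $P$ with $h(P)\le B$.

\begin{theorem}\label{t1.4}
Suppose that $r\ge1$. Then for all sufficiently large $B$ and $H$,
\[
\calN(H;B)\asymp H^m\min\{1,B^{r/2}(\log H)^{-1/2}\}.
\]
\end{theorem}

In particular, when $r=1$ a positive proportion of the $X_F$ have a rational point. We do not obtain the conclusion of Theorem \ref{t1.2} in this case, which would seem to require points $P$ with $h(P)/\log H$ unbounded.

Theorem \ref{t1.2} is proved by estimating a variance. Over the projective line one may average over a power of $H$ fibres \cite{FS}, whereas we have only a small power of $\log H$ at our disposal. The threshold is then fixed by the diagonal terms, as it is in Wooley's work on sums of three squares \cite{Woo}. Moreover, since $A$ does not satisfy weak approximation, our singular series is not an Euler product. Its mean square is controlled by an argument going back to Romanoff \cite{Rom}, but much of our labour goes into showing that it almost never vanishes in the absence of an obstruction. The same method, with simplifications, gives a version of Schinzel's Hypothesis on $A$. For $P\in\Gamma$, we fix a primitive integral vector $\bft(P)$ representing $P$.

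\begin{theorem}\label{t1.5}
Let $s\ge1$, and suppose that $r>2s$ and $\Theta(H)\to\infty$. Consider $s$-tuples of integral forms $f_i(t_0,\ldots,t_n)$ of fixed positive degrees. Call such a tuple admissible when, for every $W\ge1$, there is a point $P\in\Gamma$ for which each $f_i(\bft(P))$ is coprime to $W$. Then the admissible tuples possess a positive density. For almost all of those with coefficients bounded by $H$, there is a point $P\in\Gamma$ with $h(P)\le\Theta(H)(\log H)^{2s/r}$ for which each $|f_i(\bft(P))|$ is prime.
\end{theorem}

The analogue of Theorem \ref{t1.5} on the affine line is due to Skorobogatov and Sofos \cite{SS}, and heuristics for primes on elliptic curves of higher rank are discussed in \cite{ERW}. For the Brauer groups of conic bundles over elliptic curves we refer to \cite{Alf}, and for the Hasse principle on almost all Fano hypersurfaces to \cite{BLS}.

Implicit constants may depend on $A$, its embedding and the degrees, and on $\eps$, which denotes an arbitrarily small positive number. The letter $p$ denotes a prime, $v_p$ is the $p$-adic valuation, $\omega(d)$ is the number of primes dividing $d$, and $e(z)=e^{2\pi iz}$. We put $\psi(q)=\prod_{p|q}(1+1/p)$, so that $\psi(q)\ll\log\log 3q$. A ternary quadratic form is identified with its six coefficients. It is \emph{isotropic} if it has a non-trivial zero, so that singular forms are isotropic. A real form is \emph{indefinite} if it takes both signs.

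\section{Initial manoeuvres}
In this section we define the singular series, and reduce Theorem \ref{t1.2} to two lemmata. We suppose henceforth that $r\ge1$. Fix an isomorphism $\Gamma\cong\Gamma_{\rm tors}\times\Z^r$. When $P$ has free part $(n_1,\ldots,n_r)$, put $\|P\|=\max\{1,|n_1|,\ldots,|n_r|\}$. The theory of the N\'eron--Tate height shows that
\begin{equation}\label{2.1}
1+h(P)\asymp\|P\|^2.
\end{equation}

Let $A_k(\Q_p)$ be the kernel of reduction modulo $p^k$ on the N\'eron model of $A$. This is an open subgroup of $A(\Q_p)$, and $pA_k(\Q_p)\subseteq A_{k+1}(\Q_p)$ for $k\ge1$. The closeness of two distinct points $P,P'\in A(\Q_p)$ may be measured by the largest $k$ with $P-P'\in A_k(\Q_p)$, or by the largest $k'$ for which $P$ and $P'$ have the same image in $\mathbf P^n(\Z/p^{k'}\Z)$. There is an even number $\kappa\ge2$ such that one always has
\begin{equation}\label{2.2}
|k-k'|\le v_p(\kappa).
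\end{equation}
Indeed, for all but finitely many $p$ the closure of $A$ in $\mathbf P^n_{\Z_p}$ is the N\'eron model. For the other primes, one notes that an analytic embedding of a compact $p$-adic manifold is bi-Lipschitz (compare \cite{Sil}).

For $R\in\Gamma\setminus\{0\}$, let $D(R)=\prod_pp^k$, where for each $p$ we take $k$ maximal with $R\in A_k(\Q_p)$. For distinct $P,P'\in\Gamma$, let $q(P,P')$ be the greatest common divisor of the $2\times2$ minors formed from $\bft(P)$ and $\bft(P')$. By (\ref{2.2}) one has $D(R)\,|\,\kappa q(R,0)$, and with (\ref{2.1}) we obtain
\begin{equation}\label{2.3}
q(P,P')\,|\,\kappa D(P-P')\quad\text{and}\quad\log D(R)\ll\|R\|^2.
\end{equation}
For $u\ge1$, let $D_u$ be $\kappa$ times the product of the numbers $D(R)$ with $R\ne0$ and $\|R\|\le u$. Every prime divides some $D_u$, and
\begin{equation}\label{2.4}
\log D_u\ll u^{r+2},\qquad\psi(D_u)\ll\log2u.
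\end{equation}

Equip $\Omega=[-1,1]^m\times\prod_p\Z_p^m$ with its natural probability measure $\Prob$, and $\Gbar$ with its Haar probability measure. For $P\in A(\Q_p)$ we write $Q_F(P)$ for $Q_F(\bft)$, where $\bft\in\Z_p^{n+1}$ is a primitive representative of $P$. For $P\in A(\R)$ we use a representative of Euclidean length $1$, and for $P\in\Gamma$ we use $\bft(P)$. A change of representative merely multiplies the form and its variables by units. Note that the linear map $F\mapsto Q_F(P)$ is surjective, over $\Z_p$, $\R$ and $\Z$ respectively.

Let $F\in\Omega$ and $P\in\Gbar$. Put $\iota_p(F,P)=1$ when $Q_{F_p}(P_p)$ is isotropic over $\Q_p$, and $\iota_\infty(F,P)=1$ when $Q_{F_\infty}(P_\infty)$ is indefinite. Otherwise these functions are $0$. Let $\sigma_p$ be the measure of the set of isotropic forms in $\Z_p^6$. A form that is non-singular modulo an odd prime $p$ is isotropic, so there is an absolute constant $\beta\ge1$ with
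\begin{equation}\label{2.5}
1\le\sigma_p^{-1}\le1+\beta/p.
\end{equation}
We define
\[
\grS(F;W)=\int_{\Gbar}\iota_\infty(F,P)\prod_{p|W}\sigma_p^{-1}\iota_p(F,P)\,{\rm d}P .
\]
The sequence $\grS(F;D_x)$ $(x=1,2,\ldots)$ is a non-negative martingale on $\Omega$, and hence converges almost surely. Our singular series $\grS(F)$ is its upper limit.

Let $\calG$ be the set of $F\in\Omega$ for which there exists $P\in\Gbar$ such that $Q_{F_v}(P_v)$ is isotropic at every place $v$. Being the projection of a compact set, $\calG$ is closed. An integral $F$ with $|F|\le H$ determines a point $F^*=(F/H,(F)_p)\in\Omega$, and $F$ is eligible precisely when $F^*\in\calG$. The points $F^*$ equidistribute in $\Omega$ as $H\to\infty$.

The first of the following lemmata is established in \S\S3 and 4, and the second in \S\S5 and 6.

\begin{lemma}\label{l2.1}
For almost every $F\in\calG$, one has $\grS(F)>0$.
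\end{lemma}

\begin{lemma}\label{l2.2}
Suppose that $Y=Y(H)$ satisfies
\[
Y^r(\log H)^{-1/2}\to\infty\quad\text{and}\quad Y^2\log Y=o(\log H).
\]
Then the proportion of integral $F$ with $|F|\le H$, for which no form $Q_F(P)$ with $P\in\Gamma$ and $\|P\|\le Y$ is isotropic over $\Q$, is at most $\Prob(\grS=0)+o(1)$.
\end{lemma}

To deduce Theorem \ref{t1.2}, we may suppose that $\Theta(H)\le\log\log H$. Since $r\ge2$, we may take $Y=\Theta(H)^{1/3}(\log H)^{1/(2r)}$. By (\ref{2.1}) and the two lemmata, the proportion of $F$ having a rational point of the required kind is at least $\Prob(\calG)-o(1)$. All such $F$ are eligible. Since $\calG$ is closed, the proportion of eligible $F$ is at most $\Prob(\calG)+o(1)$. Both proportions therefore tend to $\Prob(\calG)$, and this number is positive by Theorem \ref{t1.4}, which we prove in \S6.

For Corollary \ref{c1.3} we use a theorem of Manin (see \cite{Wan} or \cite[Proposition 6.2.4]{Sko}). When the Tate--Shafarevich group is finite, every adelic point of $A$ orthogonal to ${\rm Br}\,A$ lies in $\Gbar+A(\R)^0$, where $A(\R)^0$ is the identity component. Under our hypotheses, the closure of $j!\,\Gamma$ in $A(\R)$ contains $A(\R)^0$ for every $j$, whilst $j!\,\Gamma$ shrinks to $0$ in $\prod_pA(\Q_p)$. Thus $A(\R)^0\subseteq\Gbar$. By functoriality, it follows that $F$ is eligible whenever the Brauer--Manin set of $X_F$ is non-empty, and the corollary follows from Theorem \ref{t1.2}.

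\section{The singular series: a single place}
An isotropic form may lie on the boundary of the set of isotropic forms, in which case its solubility need not persist in a neighbourhood. We show here that a compact family of fibres is rarely soluble only in this marginal way.

\begin{lemma}\label{l3.1}
Let $\calK\subseteq A(\R)$ be compact. Then for almost every $F\in\R^m$, if $Q_F(P)$ is isotropic for some $P\in\calK$, then it is indefinite for some $P\in\calK$.
\end{lemma}

\begin{proof}
Let $F$ be exceptional, with $Q_F(P)$ isotropic. In suitable coordinates one has $Q_F(P)=\sum a_iy_i^2$ with $a_1\le0\le a_3$. Choose $G_0$ with $Q_{G_0}(P)=y_3^2-y_1^2$. Then $Q_{F+uG}(P)$ is indefinite for all $u>0$ and all $G$ near $G_0$. The exceptional set, which is a Borel set, thus misses an open cone with vertex $F$. It has no point of density, and is therefore null.
\end{proof}

Call a form $Q\in\Z_p^6$ \emph{$k$-stable} when every form congruent to $Q$ modulo $p^k$ is isotropic over $\Q_p$. By Hensel's lemma, a non-singular isotropic form is $k$-stable for all large $k$.

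\begin{lemma}\label{l3.2}
There are absolute positive constants $\delta$ and $p_0$ with the following property. Let $\calK\subseteq A(\Q_p)$ be compact, and let $k\ge1$. Let $\theta_k$ be the measure of the set of $F\in\Z_p^m$ for which some form $Q_F(P)$ $(P\in\calK)$ is isotropic, but none is $k$-stable. Then $\theta_k\ll\min\{p^{-1},p^{-\delta k}\}$, and when $p>p_0$ one has $\theta_k\le p^{-\delta k}$.
\end{lemma}

\begin{proof}
We may suppose that $\calK$ is non-empty. For odd $p$, a form that is non-singular modulo $p$ is $1$-stable. By considering a single point of $\calK$, we see that $\theta_k\le3/p$. It therefore suffices to prove that
\begin{equation}\label{3.1}
\theta_k\le(1-p^{-36})^{[k/6]}
\end{equation}
for every $p$, and that for odd $p$ and an absolute constant $C$ one has
\begin{equation}\label{3.2}
\theta_k\le2(Cp^{-1/2})^{[k/2]}.
\end{equation}

We first claim that every isotropic form $Q$ is congruent modulo $p^j$ to a $(j+6)$-stable form. After a change of basis, one has $Q(x,y,0)=ax^2+bxy+cy^2$ with $a=0$. Alter $b$ and $c$ modulo $p^j$ so that both have valuation at most $j$, and let $\nu$ be the smaller valuation. If $2v_p(b)\le j+\nu+3$, we retain $a=0$. Otherwise $v_p(c)=\nu$, and we take $a=(b^2-p^{2t})/(4c)$, where $2t\in\{j+\nu+2,j+\nu+3\}$. In either case $p^j|a$, and $b^2-4ac$ is a square of valuation at most $j+\nu+3$. A perturbation modulo $p^{j+6}$ changes this discriminant by a multiple of $p^{j+\nu+6}$, and so leaves it a square. This proves the claim.

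Let $\calB_j$ be the event that some $Q_F(P)$ is congruent modulo $p^j$ to an isotropic form, and none is $j$-stable. These events decrease with $j$, and $\calB_j$ depends only on $F$ modulo $p^j$. The claim gives $\Prob(\calB_{j+6})\le(1-p^{-36})\Prob(\calB_j)$, and since $\theta_k\le\Prob(\calB_k)$ we obtain (\ref{3.1}).

Now let $p$ be odd. Any $Q\in\Z_p^6$ may be diagonalised over $\Z_p$ as $\sum a_ix_i^2$, where the valuations $\nu_i=v_p(a_i)$ satisfy $\nu_1\le\nu_2\le\nu_3\le\infty$. The numbers $\min\{\nu_i,j\}$ depend only on $Q$ modulo $p^j$. Put $I=\{i:\nu_i<j\}$. On completing squares, one finds that for any $R\in\Z_p^6$, the form $Q+p^jR$ is equivalent over $\Z_p$ to
\begin{equation}\label{3.3}
\sum_{i\in I}a_ix_i^2+p^jR'.
\end{equation}
Here $R'$ is a form in the variables $x_i$ $(i\notin I)$, congruent modulo $p$ to the restriction of $p^{-j}Q+R$ to these variables. In particular, an isotropic form with $\nu_3<j$ is $j$-stable.

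Say that $Q$ is of the \emph{first kind} at level $j$ when $\nu_3\ge j$ and $\nu_i\equiv j\pmod2$ for all $i\in I$. Say that it is of the \emph{second kind} when $\nu_2<j\le\nu_3$ and $\nu_1\not\equiv\nu_2\pmod2$. Let $\calH_j$ be the event that no $Q_F(P)$ is $(j+1)$-stable, and that some $Q_F(P)$ is of one of these kinds at level $j$ and has $\nu_3>j$. This event depends only on $F$ modulo $p^{j+1}$. We claim that its probability, conditional on $F$ modulo $p^j$, is $O(p^{-1/2})$.

Write $F=F_0+p^jG$, with $F_0$ fixed and $G$ uniformly distributed. Suppose first that some $Q_{F_0}(P)$ is of the first kind. With probability $1-O(1/p)$ the corresponding form $R'$ is non-singular modulo $p$. All three valuations of (\ref{3.3}) then have the same parity, so this form is isotropic and $(j+1)$-stable. The claim follows in this case.

In the contrary case, consider the points $P$ for which $Q_{F_0}(P)$ is of the second kind. For each of them $R'\equiv\ell(G)x_3^2\pmod p$, where $\ell$ is a non-constant affine function on $\F_p^m$. The condition $\nu_3>j$ means that $\ell(G)=0$. Exactly one of $\nu_1$ and $\nu_2$ has the parity of $j$. Hence there is a sign $\epsilon_\ell$ such that $Q_F(P)$ is $(j+1)$-stable whenever $\chi(\ell(G))=\epsilon_\ell$, where $\chi$ is the Legendre symbol modulo $p$.

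Suppose that $t$ distinct hyperplanes $\ell=0$ arise in this way, and select one point $P$ for each. We may assume that $t\ge1$. The conditional probability of $\calH_j$ is at most $t/p$. On the other hand, the $t$ events $\chi(\ell(G))=\epsilon_\ell$ each have probability $(p-1)/(2p)$. Two of them are independent if the hyperplanes are not parallel. Otherwise they have covariance $O(1/p)$, because $\sum_y\chi(y(y+c))=-1$ for $c\ne0$. By Chebyshev's inequality, the probability that none occurs is $O(1/t+1/p)$. The smaller of our two bounds is $O(p^{-1/2})$, as claimed.

Finally, suppose that $F$ is counted by $\theta_k$, with $Q=Q_F(P)$ isotropic. Then $\nu_3\ge k$. For each $j$ with $0\le j<k$ and $j\equiv\nu_1\pmod2$, the form $Q$ is of the first or second kind at level $j$, and so $\calH_j$ occurs. (If $Q=0$, either parity will do.) There are two possible parities, each giving at least $[k/2]$ values of $j$, and (\ref{3.2}) follows.
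\end{proof}

\section{The singular series: positivity}
We prove Lemma \ref{l2.1} by passing to a coset of $N\Gbar$ on which finitely many local conditions hold, and treating the other primes by a second moment. The difficulty is that fixing $P$ modulo $N\Gbar$ also fixes its reduction at primes over which we have little control. We therefore choose $N$ with care.

For squarefree $d$, let $\rho(d)$ be the exponent of the image of $\Gamma$ in the finite group $\prod_{p|d}A(\Q_p)/A_1(\Q_p)$. Put
\[
\rho_M(d)=\frac{\rho(d)}{(\rho(d),M)}\quad\text{and}\quad a(M)=\sum_{\rho(p)|M}\frac1p .
\]
Thus $\rho_M(d)|l$ if and only if $\rho(p)|Ml$ for all $p|d$. Fix $P_1\in\Gamma$ of infinite order. If $\rho_M(p)=i$, then $p|D(iMP_1)$. It follows from (\ref{2.3}) that for $M,x\ge1$ one has
\begin{equation}\label{4.1}
\sum_{\rho_M(p)\le x}1\ll M^2x^3,\qquad\sum_{\rho_M(p)\le x}\frac1p\le\log\log(3Mx)+O(1).
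\end{equation}

Call $N\ge3$ \emph{saturated} when
\begin{equation}\label{4.2}
a(Nl)\le a(N)+2\log(u+1)\quad\text{whenever $u\ge1$ and $1\le l\le N^u$.}
\end{equation}
Every natural number has a saturated multiple. For by (\ref{4.1}) the function $a(N)-2\log\log N$ tends to $-\infty$, and any multiple $N\ge3$ at which it is maximal satisfies (\ref{4.2}). This is the device by which Ramanujan defined his superior highly composite numbers.

In the next two lemmata, $N$ is a large saturated number, and $T=T(N)$ is the set of primes $p\le N^3$ with $\rho(p)|N$. By (\ref{4.1}),
\begin{equation}\label{4.3}
\sum_{p\in T}1/p=a(N)+O(1/N).
\end{equation}
Put $K=2(r+2)/\delta$, with $\delta$ as in Lemma \ref{l3.2}. We call a natural number $b$ \emph{tame} when $\log b\le(\log N)^3$ and
\[
a(Nbl)\le a(N)+2\log(K+3)+2\quad(1\le l\le N).
\]

\begin{lemma}\label{l4.1}
Suppose that $b$ is tame, and put $M=Nb$. Then
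\[
\sum_d\frac{\beta^{\omega(d)}}{d\rho_M(d)}\ll1,
\]
where the sum is over squarefree $d$ having no prime factor in $T$.
\end{lemma}

\begin{proof}
Write the sum as $\sum_is_i/i$, where $s_i$ is the sum of $\beta^{\omega(d)}/d$ over those $d$ with $\rho_M(d)=i$. By (\ref{4.1}), one has $\sum_{i\le x}s_i\ll(\log3Mx)^\beta$. A dyadic dissection therefore shows that the terms with $i>x_0=(\log N)^{3\beta}$ contribute $O(1)$.

Divide the integers $i\le x_0$ into consecutive blocks of length $I=[\log N/\log x_0]$, the last possibly shorter. The product $l$ of the members of a block is at most $N$. By tameness and (\ref{4.3}), the sum of $s_i$ over this block is at most
\[
\prod_{\substack{p\notin T\\ \rho(p)|Ml}}(1+\beta/p)\le\exp\Bigl(\beta a(Ml)-\beta\sum_{p\in T}1/p\Bigr)\ll1.
\]
The terms with $i\le x_0$ thus contribute
\[
\ll\sum_{0\le j\le x_0}(1+jI)^{-1}\ll1+I^{-1}\log x_0\ll1.\qedhere
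\]
\end{proof}

\begin{lemma}\label{l4.2}
Let $k_p$ $(p\in T)$ be independent random non-negative integers. Suppose that for all $k\ge1$ one has $\Prob(k_p\ge k)\ll\min\{p^{-1},p^{-\delta k}\}$, and that $\Prob(k_p\ge k)\le p^{-\delta k}$ when $p>\max\{p_0,\kappa\}$. Then $b=\prod_{p\in T}p^{k_p}$ is tame with probability $1-O(N^{-r-1})$.
\end{lemma}

\begin{proof}
By independence,
\begin{equation}\label{4.4}
\Prob(\Lambda\,|\,b)\ll\Lambda^{-\delta}\quad(\Lambda\ge1).
\end{equation}
Put $s=\delta/(6\log N)$. For $p\in T$ one has $p^s\le e^{\delta/2}$, and since $e^{1/2}<2$ our hypothesis gives $\E\,p^{sk_p}=1+O(1/p)$. Hence $\E\,b^s\le(\log N)^{O(1)}$, and Markov's inequality shows that $\log b\le(\log N)^3$ with probability $1-O(N^{-r-1})$.

When this bound holds, it follows from (\ref{4.1}) that the primes exceeding $N^*=\exp((\log N)^4)$ contribute less than $1$ to $a(Nbl)$, for each $l\le N$. It therefore suffices to fix $l\le N$, and to show that the event
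\begin{equation}\label{4.5}
\sum_{\substack{p\le N^*\\ \rho_{Nl}(p)|b}}\frac1p>a(N)+2\log(K+3)+1
\end{equation}
has probability $O(N^{-r-2})$.

Put $\Sigma=\sum_{p\le N^*}1/p$ and $y=\lceil(2\Sigma)^{2/\delta}\rceil$. Since $\Sigma\ll\log\log N$, we have $y!\le N$. Given primes $p_1,\ldots,p_k\le N^*$, let $\Lambda_j$ be the least common multiple of $\rho_{Nl}(p_1),\ldots,\rho_{Nl}(p_j)$, with $\Lambda_0=1$. Call the sequence a \emph{chain} when
\[
\Lambda_{j-1}\le N^K\quad\text{and}\quad\Lambda_j>y\Lambda_{j-1}\quad(1\le j\le k),
\]
and call a chain \emph{complete} when $\Lambda_k>N^K$.

If a prime $p\le N^*$ fails to extend an incomplete chain of length $k\ge0$, then $\rho(p)$ divides $Nl\Lambda_ky!$. By (\ref{4.2}), the reciprocals of these primes sum to at most $a(N)+2\log(K+3)$. Suppose now that (\ref{4.5}) holds. Then for every incomplete chain with $\Lambda_k|b$, the primes that extend it to a chain with $\Lambda_{k+1}|b$ have reciprocal sum at least $1$. Chains have bounded length, and so by starting from the empty chain we deduce that
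\[
\sum_{\substack{\text{complete chains}\\ \Lambda_k|b}}\frac1{p_1\cdots p_k}\ge1.
\]
A complete chain has $\Lambda_k\ge y^{k/2}N^{K/2}$. By (\ref{4.4}), the expectation of the last sum is therefore
\[
\ll\sum_{k\ge1}\Sigma^ky^{-k\delta/2}N^{-K\delta/2}\le N^{-r-2},
\]
and the lemma follows from Markov's inequality.
\end{proof}

We can now prove Lemma \ref{l2.1}. Choose saturated numbers $N_1|N_2|\cdots$ with $j!\,|\,N_j$. The sets $T(N_j)$ increase to the set of all primes. Let $\Gamma_\infty$ be the closure of $\Gamma$ in $A(\R)$, a compact Lie group. By Lemma \ref{l3.1}, for almost every $F_\infty$ there is a number $\eta=\eta(F_\infty)>0$ with the following property. On each component of $\Gamma_\infty$ on which $Q_{F_\infty}$ is somewhere isotropic, it is indefinite on a subset of relative measure at least $\eta$.

Take $N=N_j$, with $j$ so large that $T=T(N)$ contains the prime factors of $\kappa$, and $N$ is divisible by the number of components of $\Gamma_\infty$. Consider one of the $O(N^r)$ cosets $\calC$ of $N\Gbar$ in $\Gbar$. For $p\in T$, let $k\ge1$ be minimal such that $Q_{F_p}(P_p)$ is $k$-stable for some $P\in\calC$, and put $k_p=k-1+v_p(\kappa)$. If there is no such $k$, put $k_p=0$. In the former case $Np^{k_p}\Gbar$ projects into $A_{k_p+1}(\Q_p)$, so (\ref{2.2}) shows that
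\begin{equation}\label{4.6}
\iota_p(F,\cdot)=1\quad\text{throughout}\quad P+Np^{k_p}\Gbar.
\end{equation}
By Lemma \ref{l3.2}, the variables $k_p$ satisfy the hypotheses of Lemma \ref{l4.2}. Thus with probability $1-O(1/N)$, the number $b(\calC)=\prod_{p\in T}p^{k_p}$ is tame for every $\calC$. By the Borel--Cantelli lemma, this holds almost surely for all large $j$. Lemma \ref{l3.2} also shows that, almost surely, the integer $k$ above exists whenever $\iota_p(F,\cdot)$ is not identically zero on $\calC$.

Now let $F\in\calG$ lie outside the null sets just described, and let $j$ be large. Choose a coset $\calC$ containing a point at which the form is isotropic at every place, and put $M=Nb(\calC)$. By (\ref{4.6}) and the Chinese Remainder Theorem, there is a coset $\calC'\subseteq\calC$ of $M\Gbar$ on which $\iota_p=1$ for all $p\in T$. The normalised measures on $\calC$ and $\calC'$ project to the normalised measure on one and the same component of $\Gamma_\infty$. Hence $\iota_\infty=1$ on a proportion at least $\eta$ of $\calC'$.

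We keep $F_\infty$ and $F_p$ $(p\in T)$ fixed, and let the other components vary. Let $\Upsilon_x$ be the mean value over $P\in\calC'$ of
\[
\iota_\infty(F,P)\prod_{\substack{p|D_x\\ p\notin T}}\sigma_p^{-1}\iota_p(F,P).
\]
Then $\E\Upsilon_x\ge\eta$, and $\grS(F;D_x)\ge\text{meas}(\calC')\Upsilon_x$.

Suppose that $p\notin T$ and $P_p-P'_p\notin A_1(\Q_p)$. Then representatives of $P_p$ and $P'_p$ are linearly independent modulo $p$. By taking powers of dual linear forms, one sees that the map $F_p\mapsto(Q_{F_p}(P_p),Q_{F_p}(P'_p))$ is onto $\Z_p^{12}$. Thus $\sigma_p^{-2}\iota_p(F,P)\iota_p(F,P')$ has expectation $1$. For any other pair $P,P'$, this expectation is at most $1+\beta/p$, by (\ref{2.5}). The proportion of $R\in M\Gbar$ having $R_p\in A_1(\Q_p)$ for all $p|d$ is at most $1/\rho_M(d)$. On expanding the product, we deduce from Lemma \ref{l4.1} that $\E\Upsilon_x^2\le C_0$, for a constant $C_0$ independent of $j$ and $x$.

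By the Paley--Zygmund inequality, one has $\Upsilon_x\ge\eta/2$ with probability at least $\eta^2/(4C_0)$. With at least the same probability this happens for infinitely many $x$, and then $\grS>0$. We have therefore shown that for almost every $F\in\calG$, and all large $j$,
\[
\Prob\bigl(\grS>0\mid F_\infty,(F_p)_{p\in T(N_j)}\bigr)\ge\eta(F_\infty)^2/(4C_0).
\]
By L\'evy's zero-one law, the left hand side tends almost surely to the indicator function of the event $\grS>0$. This completes the proof of Lemma \ref{l2.1}.

\section{The sieve estimates}
The proportion of ternary forms of height $H$ that are isotropic over $\Q$ has order $(\log H)^{-1/2}$. The upper bound is due to Serre \cite{Ser} and the lower bound to Hooley \cite{Hoo}, and an asymptotic formula has recently been found by Gamburd, Ghosh, Sarnak and Whang \cite{GGSW}. We require versions of these bounds for small cubes and residue classes, which we now derive.

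Let $L=[H^{0.99}]$, and partition $\Z^6$ into \emph{cubes}, namely the translates of $[0,L)^6$ by $L\Z^6$. Write $\calB(Q)$ for the cube containing $Q$. For a function $g$ on $\Z^6$, put
\[
g_q(Q)=(q/L)^6\sum_{\substack{Q'\in\calB(Q)\\ Q'\equiv Q\ ({\rm mod}\ q)}}g(Q').
\]
Define $w(Q)=(\log H)^{1/2}$ when $Q$ is isotropic over $\Q$, and $w(Q)=0$ otherwise.

We use Iwaniec's half dimensional sieve (see \cite{Iwa} and \cite[Theorem 11.13]{FI}) in the following form. Consider a finite set with non-negative weights, in which certain elements are excluded at each prime of some set. All primes below belong to this set. Suppose that for squarefree $d$, the elements excluded at every $p|d$ have weight $\gamma(d)X+r_d$. Here $\gamma$ is multiplicative, $0\le\gamma(p)<1$, and
\[
\prod_{u\le p<z}(1-\gamma(p))^{-1}\le\Bigl(\frac{\log z}{\log u}\Bigr)^{1/2}\Bigl(1+\frac C{\log u}\Bigr)\quad(2\le u<z).
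\]
Fix $s>1$, and let $z$ be large in terms of $s$ and $C$. Then the weight $S$ of the elements excluded at no prime $p<z$ satisfies
\begin{equation}\label{5.1}
c_1X\Pi-\sum_{d\le z^s}|r_d|\le S\le c_2X\Pi+\sum_{d\le z^s}|r_d|,
\end{equation}
where $\Pi=\prod_{p<z}(1-\gamma(p))$, and $c_1,c_2>0$ depend only on $s$. In our applications $\gamma(p)=1/(2p)+O(p^{-2})$, and $C$ is absolute.

For odd $p$, let $\calN_p\subseteq\F_p^6$ be the set of forms $l\overline l$, where $l$ is a linear form over $\F_{p^2}$ and $\overline l$ is its conjugate. This set consists of the forms of rank at most $1$, together with the forms of rank $2$ that do not factorise over $\F_p$. Any other form has a non-singular zero, so that all its lifts are isotropic over $\Q_p$. We regard $\xi\in\Z^6$ as a symmetric matrix $(\xi_{ij})$, and pair it with $Q=\sum_{i\le j}a_{ij}x_ix_j$ by writing $\xi\cdot Q=\sum_{i\le j}\xi_{ij}a_{ij}$. Put
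\[
\gamma_p(\xi)=p^{-6}\sum_{Q\in\calN_p}e(\xi\cdot Q/p).
\]

\begin{lemma}\label{l5.1}
One has $\gamma_p(0)=1/(2p)+O(p^{-2})$. When $\xi$ has rank $t$ modulo $p$, one has $\gamma_p(\xi)\ll p^{-1-t}$.
\end{lemma}

\begin{proof}
Since $\xi\cdot(l\overline l)=\sum_{i,j}\xi_{ij}l_i\overline l_j$, we find on diagonalising $\xi$ over $\F_p$ that
\[
\sum_le(\xi\cdot(l\overline l)/p)=(-p)^tp^{6-2t}.
\]
A member of $\calN_p$ arises from $2(p+1)$ forms $l$ if it has rank $2$, and from $p+1$ if it has rank $1$. Consequently,
\[
p^6\gamma_p(\xi)=\frac{(-1)^tp^{6-t}}{2(p+1)}+\frac12\sum_{\text{rank}\,Q=1}e(\xi\cdot Q/p)+O(1).
\]
The last sum equals $p\nu-(p^2+p+1)$, where $\nu$ is the number of zeros of $\xi$ in $\mathbf P^2(\F_p)$. It is therefore $O(p^2)$ when $t\ge1$, and $O(p^3)$ when $t=0$. Both conclusions follow.
\end{proof}

\begin{lemma}\label{l5.2}
Whenever $q\le H^{1/1000}$, one has $w_q(Q)\ll\psi(q)^{1/2}$ for all $Q$.
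\end{lemma}

\begin{proof}
We sift the forms in $\calB(Q)$ congruent to $Q$ modulo $q$. At each $p\nmid2q$, exclude the forms whose reduction lies in $\calN_p$ and has rank $2$, and whose determinant is not divisible by $p^2$. Such forms are anisotropic over $\Q_p$. They fill a proportion $1/(2p)+O(p^{-2})$ of the classes modulo $p^2$. We may take $X=(L/q)^6$, with $r_d\ll d^2(L/q)^5$. With $z=H^{1/10}$ and $s=2$, one has $\Pi\ll\psi(q)^{1/2}(\log H)^{-1/2}$, and the lemma follows from (\ref{5.1}).
\end{proof}

\begin{lemma}\label{l5.3}
There is an absolute constant $c>0$ with the following property. Let $W$ be even, and let $H$ be large in terms of $W$. Suppose that every form in $\calB(Q)$ is indefinite, with coefficients bounded by $H^{1.001}$. Suppose also that $Q$ is $v_p(W)$-stable at each $p|W$. Then
\[
w_W(Q)\ge c\prod_{p|W}\sigma_p^{-1}.
\]
\end{lemma}

\begin{proof}
Fix a non-zero smooth function $\phi$ supported in $(0,1)^6$, with $0\le\phi\le1$, and let $Q_0$ be the corner of $\calB(Q)$. We sift the forms $Q'\equiv Q\pmod W$, with weights $\phi((Q'-Q_0)/L)$, excluding $\calN_p$ at each $p\nmid W$. We take
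\[
z=H^{1.51},\quad z^s=H^{1.55},\quad X=\widehat\phi(0)(L/W)^6,\quad\gamma(p)=\gamma_p(0).
\]

A surviving form is isotropic over $\R$, and over $\Q_p$ for all $p<z$. Either it is singular, or its determinant, which is $O(H^{3.003})$, has at most one prime factor $p\ge z$. By Hilbert reciprocity, the number of places at which a non-singular ternary form is anisotropic is even. Every surviving form is therefore isotropic over $\Q$. Also, since $\sigma_p\ge1-\gamma(p)$ for odd $p$, we have
\[
\Pi\gg(\log H)^{-1/2}\prod_{p|W}\sigma_p^{-1}.
\]
It thus suffices to prove that
\begin{equation}\label{5.2}
\sum_{d\le H^{1.55}}|r_d|\ll_WXH^{-1/10}.
\end{equation}

Given $d$, write $Q'=Q_1+WR$, where $Q_1\equiv0\pmod d$. The sets $\calN_p$ are invariant under multiplication by non-zero scalars, so Poisson summation in $R$ gives
\[
r_d\ll_WX\sum_{0<|\xi|\le H^\eps d/L}\ \prod_{p|d}|\gamma_p(\xi)|+XH^{-10}.
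\]
Consider the range $\Delta/2<d\le\Delta$, and put $\Xi=H^\eps\Delta/L$. We may suppose that $1\le\Xi\ll H^{0.56+\eps}$.

Let $\xi$ have rank $t\ge1$ over $\Q$, and rank $t_p$ modulo $p$. Let $\mu$ be a non-zero $t\times t$ minor of $\xi$, so that $\mu\ll\Xi^t$. The product $\prod_{p|d}p^{t-t_p}$ divides both $\mu$ and $(d,\mu)^t$, and so is at most $(d,\mu)|\mu|^{1-1/t}$. Lemma \ref{l5.1} therefore yields
\[
\sum_{\Delta/2<d\le\Delta}\ \prod_{p|d}|\gamma_p(\xi)|\ll H^\eps\Delta^{-1-t}\Xi^{t-1}\sum_{d\le\Delta}(d,\mu)\ll H^{5\eps}L^{-t}\Xi^{-1}.
\]

The number of $\xi$ of rank $t$ with $|\xi|\le\Xi$ is $O(\Xi^{2t+\eps})$. This is trivial for $t=3$. For $t=1$ one has $\xi=a\mathbf u\mathbf u^T$, with $a$ and $\mathbf u$ integral, giving $O(\Xi^{3/2})$ choices. For $t=2$, there are $O(\Xi^3)$ matrices with zero diagonal, and otherwise we may suppose that $\xi_{11}\ne0$. The equation $\det\xi=0$ then reads
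\[
(\xi_{11}\xi_{22}-\xi_{12}^2)(\xi_{11}\xi_{33}-\xi_{13}^2)=(\xi_{11}\xi_{23}-\xi_{12}\xi_{13})^2.
\]
If the right hand side is non-zero, the divisor bound leaves $O(\Xi^\eps)$ choices for $\xi_{22}$ and $\xi_{33}$ once the other four entries are fixed. If it is zero, then $\xi_{23}$ and one of $\xi_{22},\xi_{33}$ are determined by the first row. This confirms the asserted count.

The range in question consequently contributes
\[
\ll_WXH^{6\eps}\sum_{t=1}^3L^{-t}\Xi^{2t-1}+XH^{-8}\ll XH^{-0.17+11\eps}
\]
to the sum in (\ref{5.2}). Summing over dyadic ranges completes the proof.
\end{proof}

\section{The variance}
We write $\langle\,\cdot\,\rangle$ for the average over integral $F$ with $|F|\le H$. Let $c_0>0$ be a small constant, and suppose that $1\le Y\le c_0(\log H)^{1/2}$. Let $\calP$ be the set of $P\in\Gamma$ with $\|P\|\le Y$, and put $J=\text{card}(\calP)$, so that $J\asymp Y^r$. By (\ref{2.1}) and (\ref{2.3}), for distinct $P,P'\in\calP$ both $|\bft(P)|$ and $D(P-P')$ are at most $H^{O(c_0^2)}$. In particular, the cubes $\calB(Q_F(P))$ satisfy the size condition of Lemma \ref{l5.3}. Our counting function, and its approximation, are
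\[
Z(F)=J^{-1}\sum_{P\in\calP}w(Q_F(P))\quad\text{and}\quad Z_W(F)=J^{-1}\sum_{P\in\calP}w_W(Q_F(P)).
\]
We first show that two fibres interact only through the modulus $q(P,P')$.

\begin{lemma}\label{l6.1}
Let $P,P'\in\calP$ be distinct, and let $q\le H^{1/1000}$ be a multiple of $q(P,P')$. Suppose that $g$ and $g'$ are bounded by a fixed power of $\log H$. Then
\[
\bigl\langle(g-g_q)(Q_F(P))\,g'(Q_F(P'))\bigr\rangle\ll H^{-1/1000}.
\]
Also, one has $\langle(g-g_1)(Q_F(P))\rangle\ll H^{-1/1000}$.
\end{lemma}

\begin{proof}
Write $\mathbf v=\bft(P)$ and $\mathbf v'=\bft(P')$. There is an integral linear form $l_0$ with $l_0(\mathbf v)=1$. By combining the forms $v'_jt_i-v'_it_j$, we find another, say $l$, with $l(\mathbf v)=q$ and $l(\mathbf v')=0$. Their coefficients may be taken to be $\ll H^{O(c_0^2)}$ and $\ll qH^{O(c_0^2)}$, respectively. Put $L'=[H^{0.995}]$, and for each integral $R=(R_{ij})\in[1,L']^6$ define
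\[
G_R=\bigl(R_{ij}\,l\,l_0^{(d_i+d_j)/2-1}\bigr)_{i\le j}.
\]
Then $|G_R|\ll H^{0.997}$, so replacing $F$ by $F+G_R$ alters our average by $O(H^{\eps-0.003})$. This substitution fixes $Q_F(P')$, and replaces $Q_F(P)$ by $Q_F(P)+qR$.

Now average over $R$. The points $Q_F(P)+qR$ fill a residue class modulo $q$ in a box of side $qL'$. All but a proportion $O(L/L')$ of them lie in cubes contained in this box. On the intersection of such a cube with the residue class, the mean of $g-g_q$ is $O(H^\eps q/L)$. This gives the first conclusion. The second follows in the same way, with $l=l_0$ and $q=1$.
\end{proof}

We shall twice use the following consequence of a packing argument. If $\lambda$ is the least value of $\|R\|$ on the non-zero elements of a subgroup $\Gamma'\subseteq\Gamma$, then
\begin{equation}\label{6.1}
\text{card}\{R\in\Gamma'\setminus\{0\}:\|R\|\le2Y\}\ll J\lambda^{-r}.
\end{equation}

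We pause to prove Theorem \ref{t1.4}. Lemmata \ref{l5.2} and \ref{l6.1} show that
\begin{equation}\label{6.2}
\langle w(Q_F(P))\rangle\ll1,
\end{equation}
so the proportion of $F$ with $Z(F)>0$ is $O(J(\log H)^{-1/2})$. In the other direction, a proportion $\frac14+o(1)$ of all $F$ have $f_{11}(\bft(P))>L$ and $f_{22}(\bft(P))<-L$. For these, every form in $\calB(Q_F(P))$ is indefinite. The form $x_1x_2$ is $1$-stable at $2$, so Lemma \ref{l5.3} with $W=2$ gives $w_1\gg1$ on such a cube. Thus $\langle Z\rangle\gg1$, by Lemma \ref{l6.1}.

Next, apply Lemmata \ref{l5.2} and \ref{l6.1} with $q=\kappa D(P-P')$. In view of (\ref{6.2}), we obtain
\[
\langle Z^2\rangle\ll J^{-1}(\log H)^{1/2}+J^{-1}\sum_{\substack{R\ne0\\ \|R\|\le2Y}}\psi(D(R)).
\]
Here $\psi(D(R))$ is the sum of $1/d$ over squarefree $d|D(R)$. For each $d$, the points $R$ in question form a subgroup when $0$ is adjoined. If this has a non-zero element with $\|R\|\le u$, then $d|D_u$. By (\ref{6.1}) and (\ref{2.4}), the last term above is therefore $\ll\sum_{i\ge0}2^{-ir}\psi(D_{2^i})\ll1$. By Cauchy's inequality, the proportion of $F$ with $Z(F)>0$ is $\gg\min\{1,J(\log H)^{-1/2}\}$. On recalling (\ref{2.1}), we obtain Theorem \ref{t1.4} when $B$ is at most a small multiple of $\log H$. For larger $B$ it follows by monotonicity.

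\begin{lemma}\label{l6.2}
Let $Y$ be as in Lemma \ref{l2.2}, and let $W=D_x^j$, where $x$ and $j$ are fixed natural numbers. Then
\[
\limsup_{H\to\infty}\,\langle(Z-Z_W)^2\rangle\ll x^{-r}\log2x,
\]
with an implicit constant independent of $x$ and $j$.
\end{lemma}

\begin{proof}
Expand the square as a sum over pairs $P,P'$. By (\ref{6.2}) and Lemma \ref{l5.2}, the diagonal terms contribute $O(J^{-1}(\log H)^{1/2})$, which is $o(1)$.

For $R\ne0$, write $q_R$ for the least common multiple of $W$ and $\kappa D(R)$. Consider a pair with $R=P-P'\ne0$, and put $q=q_R$. By two applications of Lemma \ref{l6.1}, we may replace $w-w_W$ by $w_q-w_W$ in both factors, with an error that is uniformly $o(1)$. By the inequality $2ab\le a^2+b^2$ and symmetry, it remains to bound
\begin{equation}\label{6.3}
J^{-2}\sum_{P\ne P'}\bigl\langle(w_q-w_W)^2(Q_F(P))\bigr\rangle .
\end{equation}

For a cube $\calB$ and $\alpha\in(\Q/\Z)^6$, put
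\[
\widehat w(\alpha)=L^{-6}\sum_{Q\in\calB}w(Q)e(-\alpha\cdot Q),
\]
and let $\calE_d(\calB)$ be the sum of $|\widehat w(\alpha)|^2$ over $\alpha$ of exact order $d$. On $\calB$ one has $w_q(Q)=\sum_{q\alpha=0}\widehat w(\alpha)e(\alpha\cdot Q)$. Parseval's identity and Lemma \ref{l5.2} therefore give
\begin{equation}\label{6.4}
\sum_{d|q}\calE_d(\calB)\ll\psi(q)\quad(q\le H^{1/1000}).
\end{equation}
Likewise, the mean of $(w_q-w_W)^2$ over $\calB$ is $\sum_{d|q,\,d\nmid W}\calE_d(\calB)+o(1)$. By the second part of Lemma \ref{l6.1}, the expression (\ref{6.3}) is thus at most
\begin{equation}\label{6.5}
\sup_{\calB}\ J^{-1}\sum_{\substack{R\ne0\\ \|R\|\le2Y}}\ \sum_{\substack{d|q_R\\ d\nmid W}}\calE_d(\calB)+o(1).
\end{equation}

The condition $d|q_R$ means that $v_p(D(R))\ge v_p(d)-v_p(\kappa)$ for each $p$ with $v_p(d)>v_p(W)$. It therefore defines the non-zero elements of a subgroup of $\Gamma$. Let $\lambda_d$ be the least value of $\|R\|$ on these elements. When $\|R\|\le x$ one has $q_R=W$, and so $\lambda_d>x$ whenever $d\nmid W$. By (\ref{6.1}), the quantity under the supremum in (\ref{6.5}) is
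\begin{equation}\label{6.6}
\ll\sum_{x<\lambda_d\le2Y}\lambda_d^{-r}\calE_d(\calB).
\end{equation}

Let $x\le u\le4Y$. By (\ref{2.3}), each number $D(R)$ with $\|R\|\le u$ is $H^{o(1)}$. By (\ref{2.4}), we may therefore group these numbers into $O(1+u^{r+2}/\log H)$ products $V$, each at most $H^{1/2000}$. Every $d$ with $\lambda_d\le u$ divides one of the numbers $\kappa WV$, and all prime factors of these numbers divide $D_u$. We deduce from (\ref{6.4}) and (\ref{2.4}) that
\[
\sum_{\lambda_d\le u}\calE_d(\calB)\ll\Bigl(1+\frac{u^{r+2}}{\log H}\Bigr)\log2u.
\]
Summing over $u=2^ix$, we find that (\ref{6.6}) is
\[
\ll x^{-r}\log2x+Y^2(\log Y)/\log H.
\]
The last term is $o(1)$ by hypothesis, and the lemma follows.
\end{proof}

We now complete the proof of Lemma \ref{l2.2}, and with it that of Theorem \ref{t1.2}. Let $W=D_x^j$. For $F\in\Omega$ and $P\in\Gbar$, let $\tau$ be the smaller of the maxima of $Q_{F_\infty}(P_\infty)$ and $-Q_{F_\infty}(P_\infty)$ on the unit sphere. When $Q_{F_p}(P_p)$ is $v_p(W)$-stable for all $p|W$, put
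\[
\phi_j(F,P)=\max\{0,\min\{1,j\tau-1\}\}\prod_{p|W}\sigma_p^{-1},
\]
and otherwise put $\phi_j(F,P)=0$. This function is continuous on $\Omega\times\Gbar$. Write $\grT_j(F)$ for its integral over $\Gbar$.

Suppose that $F$ is integral, that $P\in\calP$, and that $\phi_j(F^*,P)>0$. Divide a form in $\calB(Q_F(P))$ by $H$, and replace each $x_i$ by $|\bft(P)|^{-d_i/2}x_i$, using the Euclidean length. The resulting form lies within $O(L/H)$ of the one defining $\tau$, and $\tau>1/j$. It is therefore indefinite when $H$ is large. Lemma \ref{l5.3} consequently gives
\[
Z_W(F)\ge cJ^{-1}\sum_{P\in\calP}\phi_j(F^*,P)=c\,\grT_j(F^*)+o(1),
\]
uniformly in $F$. Here we have used the equidistribution of $\calP$ in $\Gbar$, which follows from Weyl's criterion because $\Gamma$ is dense in $\Gbar$.

Let $\eta>0$. If $Z(F)=0$ and $\grT_j(F^*)>\eta$, then $|Z(F)-Z_W(F)|\ge c\eta/2$. By Lemma \ref{l6.2}, the upper limit of the proportion of $F$ with $Z(F)=0$ is thus at most
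\[
\Prob(\grT_j\le\eta)+O(\eta^{-2}x^{-r}\log2x).
\]
Since singular forms have measure zero, $\grT_j$ increases almost surely to $\grS(\,\cdot\,;D_x)$ as $j\to\infty$. Letting first $j$ and then $x$ tend to infinity, we obtain the bound $\Prob(\grS\le\eta)$. Lemma \ref{l2.2} follows on letting $\eta\to0$.

\section{Prime values at rational points}
To prove Theorem \ref{t1.5}, we let $F=(f_1,\ldots,f_s)$, and take $Q_F(\bft)$ to be the vector $(f_1(\bft),\ldots,f_s(\bft))$. Cubes are now formed in $\Z^s$. The local condition at $p$ is that every entry be a $p$-adic unit, and there is no condition at the real place. Thus $\iota_\infty=1$ and $\sigma_p=(1-1/p)^s$, and (\ref{2.5}) holds with $\beta=2^{s+1}$. By compactness, $F$ is admissible if and only if $F^*\in\calG$.

The local condition depends only on the vector modulo $p$, so the numbers $\theta_k$ of Lemma \ref{l3.2} now vanish. The argument of \S4 used only \S3, the bound (\ref{2.5}) and the surjectivity of the evaluation maps. Lemma \ref{l2.1} therefore remains valid.

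Put $w(Q)=(\log H)^s$ when every entry of $Q$ is a prime up to sign, and $w(Q)=0$ otherwise. In place of Lemma \ref{l5.2}, the Brun--Titchmarsh inequality gives
\[
w_q(Q)\ll\psi(q)^s\quad(q\le H^{1/1000}).
\]
For fixed $W$, each reduced class modulo $W$ contains $(1+o(1))y^{0.9}/(\varphi(W)\log y)$ primes in the interval $(y,y+y^{0.9}]$ (see \cite{HI}). In place of Lemma \ref{l5.3}, we thus have $w_W(Q)\gg\prod_{p|W}\sigma_p^{-1}$ for large $H$, whenever the entries of $Q$ are coprime to $W$ and bounded by $H^{1.001}$. The implicit constant is independent of $W$.

Lemma \ref{l6.1} is unchanged. In the proof of Lemma \ref{l6.2}, the diagonal terms now contribute $O(J^{-1}(\log H)^s)$, and the right hand side of (\ref{6.4}) becomes $\psi(q)^{2s}$. We obtain
\[
\langle(Z-Z_W)^2\rangle\ll\frac{(\log2x)^{2s}}{x^r}+\frac{(\log H)^s}{Y^r}+\frac{Y^2(\log Y)^{2s}}{\log H}+o(1).
\]
We may suppose that $\Theta(H)\le\log\log H$, and take $Y=\Theta(H)^{1/3}(\log H)^{s/r}$. Since $r>2s$, the second and third terms tend to zero. The argument concluding \S6, with the factor involving $\tau$ omitted, shows that $Z(F)=0$ for a proportion at most $\Prob(\grS=0)+o(1)$ of all $F$. As in \S2, both the admissible tuples and those with $Z(F)>0$ then have density $\Prob(\calG)$.

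Finally, one has $w_1\gg1$ on all the relevant cubes, whence $\langle Z\rangle\gg1$. Also, $\psi(q)^s$ is at most the sum of $\beta^{\omega(d)}/d$ over squarefree $d|q$. The proof of Theorem \ref{t1.4} therefore gives
\[
\langle Z^2\rangle\ll1+\sum_{i\ge0}2^{-ir}\psi(D_{2^i})^\beta\ll1.
\]
By Cauchy's inequality the density $\Prob(\calG)$ is positive, and Theorem \ref{t1.5} is proved.

\begin{thebibliography}{99}

\bibitem{AW} N. Achenjang and K. Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.

\bibitem{Alf} A. Alfaraj, \emph{Brauer groups of conic bundles over elliptic curves}, arXiv:2509.16051.

\bibitem{BN} J. Berg and M. Nakahara, \emph{Rational points on conic bundles over elliptic curves}, Math. Z. \textbf{300} (2022), 2429--2449.

\bibitem{BLMN} S. Bhakta, D. Loughran, S. L. Rydin Myerson and M. Nakahara, \emph{The elliptic sieve and Brauer groups}, Proc. London Math. Soc. (3) \textbf{126} (2023), 1884--1922.

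\bibitem{BLS} T. D. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. (2) \textbf{197} (2023), 1115--1203.

\bibitem{BMS} T. D. Browning, L. Matthiesen and A. N. Skorobogatov, \emph{Rational points on pencils of conics and quadrics with many degenerate fibers}, Ann. of Math. (2) \textbf{180} (2014), 381--402.

\bibitem{BST} T. D. Browning, E. Sofos and J. Ter\"av\"ainen, \emph{Bateman--Horn, polynomial Chowla and the Hasse principle with probability $1$}, arXiv:2212.10373.

\bibitem{CPS} J.-L. Colliot-Th\'el\`ene, A. P\'al and A. N. Skorobogatov, \emph{Pathologies of the Brauer--Manin obstruction}, Math. Z. \textbf{282} (2016), 799--817.

\bibitem{CSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces, I and II}, J. Reine Angew. Math. \textbf{373} (1987), 37--107 and \textbf{374} (1987), 72--168.

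\bibitem{ERW} G. Everest, P. Rogers and T. Ward, \emph{A higher-rank Mersenne problem}, Algorithmic number theory (Sydney, 2002), Lecture Notes in Comput. Sci. \textbf{2369}, Springer, 2002, pp. 95--107.

\bibitem{FS} C. Frei and E. Sofos, \emph{Random conic bundle surfaces satisfy the Hasse principle}, arXiv:2604.07047.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de cribro}, Amer. Math. Soc., Providence, 2010.

\bibitem{GGSW} A. Gamburd, A. Ghosh, P. Sarnak and J. P. Whang, \emph{On indefinite integral ternary quadratic forms}, arXiv:2603.05849.

\bibitem{GZ} B. H. Gross and D. B. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.

\bibitem{Hoo} C. Hooley, \emph{On ternary quadratic forms that represent zero, II}, J. Reine Angew. Math. \textbf{602} (2007), 179--225.

\bibitem{HI} M. N. Huxley and H. Iwaniec, \emph{Bombieri's theorem in short intervals}, Mathematika \textbf{22} (1975), 188--194.

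\bibitem{Iwa} H. Iwaniec, \emph{The half dimensional sieve}, Acta Arith. \textbf{29} (1976), 69--95.

\bibitem{Kol} V. A. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift, Vol. II, Birkh\"auser, 1990, pp. 435--483.

\bibitem{Rom} N. P. Romanoff, \emph{\"Uber einige S\"atze der additiven Zahlentheorie}, Math. Ann. \textbf{109} (1934), 668--678.

\bibitem{Ser} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de ${\rm Br}_2(\mathbf Q(T_1,\ldots,T_n))$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990), 397--402.

\bibitem{Sil} J. H. Silverman, \emph{Arithmetic distance functions and height functions in Diophantine geometry}, Math. Ann. \textbf{279} (1987), 193--216.

\bibitem{Sko} A. N. Skorobogatov, \emph{Torsors and rational points}, Cambridge University Press, 2001.

\bibitem{SS} A. N. Skorobogatov and E. Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. \textbf{231} (2023), 673--739.

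\bibitem{Wan} L. Wang, \emph{Brauer--Manin obstruction to weak approximation on abelian varieties}, Israel J. Math. \textbf{94} (1996), 189--200.

\bibitem{Woo} T. D. Wooley, \emph{On Linnik's conjecture: sums of squares and microsquares}, Int. Math. Res. Not. (2014), no. 20, 5713--5736.

\end{thebibliography}
\end{document}
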